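\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\pointir{\unskip . --- \ignorespaces}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{alemma}{Lemma}
\renewcommand{\thealemma}{A.\arabic{alemma}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\q}{\mathfrak q}
\newcommand{\z}{\mathfrak z}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ad}{\mathrm{ad}\,}
\newcommand{\fin}{\hfill$\Box$\medskip}

\title{\bf Bounded multiplicity Theorems\\ for $p$-adic symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the first part we fix a $p$-adic symmetric space $G/H$, with no condition on $p$. We prove that the number of independent $H$-invariant linear forms on an irreducible representation of $G$ has a bound which does not depend on the representation. The method is Harish-Chandra's descent, applied to the Fourier transform of the character; no construction of supercuspidal representations is needed.\hfill\break
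In the second part we make the bound independent of $p$. For symmetric spaces over the completions of a number field this proves a conjecture of Aizenbud and Avni.
\end{abstract}

\centerline{\bf Introduction}
\vskip 0.5cm

Let $F$ be a finite extension of $\Q_p$, let $G$ be a connected reductive group over $F$ and let $\theta$ be an $F$-automorphism of $G$ with $\theta^2=1$. We use the same letter for an algebraic group and for its group of rational points. Let $H$ be a group lying between $(G^\theta)^0$ and $G^\theta$. A character of $H$ is called unramified if it is trivial on every compact subgroup. We shall prove:

\vskip 0.4cm
\noindent{\bf Theorem 1:} {\sl For every integer $N$ there is a constant $C(N)$ with the following property. If $[F:\Q_p]\dim G\leq N$, if $\pi$ is an irreducible smooth complex representation of $G$ and if $\chi$ is an unramified character of $H$, then
\[\dim\Hom_H(\pi,\chi)\leq C(N).\]}

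Let ${\mathcal S}(X)$ be the space of locally constant, compactly supported functions on the set $X$ of rational points of the variety $G/G^\theta$.

\vskip 0.4cm
\noindent{\bf Theorem 1$'$:} {\sl The dimension of $\Hom_G({\mathcal S}(X),\pi)$ is bounded by a constant depending only on $[F:\Q_p]\dim G$.}
\vskip 0.4cm

Aizenbud and Avni \cite{AA1} conjectured that the multiplicities of a spherical space are bounded, uniformly in the representation and in the local field of characteristic 0. Theorem 1$'$ proves this for symmetric spaces, when $F$ runs through the non archimedean completions of any number field. Some condition on the degree is necessary. Indeed, for $G=GL(1)$ and $\theta(t)=t^{-1}$, the trivial representation has multiplicity $|F^*/F^{*2}|$, and this is unbounded when $F$ runs through the extensions of $\Q_2$.

Both Theorems follow from the next two, in which $F=\Q_p$, the group $G$ is semi-simple and simply connected, and $H=G^\theta$.

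\vskip 0.4cm
\noindent{\bf Theorem 2:} {\sl Fix $p$, $G$ and $\theta$. Then $\dim\Hom_H(\pi,\chi)$ is bounded when $\pi$ runs through the irreducible supercuspidal representations and $\chi$ through the unramified characters.}
\vskip 0.4cm
\noindent{\bf Theorem 2$'$:} {\sl For every $N$ there are constants $p_0(N)$ and $C_0(N)$ such that, if $\dim G\leq N$ and $p>p_0(N)$, the bound in Theorem 2 may be taken equal to $C_0(N)$.}
\vskip 0.4cm

The main point is Theorem 2, and our proof of it uses Harish-Chandra's descent, as do Rallis and Schiffmann \cite{RS}. They transport an invariant distribution to the Lie algebra and confine its support by two descents, that of Harish-Chandra and one of Frobenius type. They also use the fact that the Fourier transform is confined in the same way. Their aim is a symmetry which gives multiplicity one; the proof was completed in \cite{AGRS}. For a general symmetric space multiplicity one is false, but Harish-Chandra's descent can still be used if it is performed at infinity on the Fourier side.

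We take a sequence of representations and transport their characters to the Lie algebra. Harish-Chandra's descent shows that the supports of the Fourier transforms contain points which stay at a bounded distance from the center of one fixed centralizer $\g_1$. An intertwining argument then confines the matrix coefficients and the invariant forms to the corresponding group $G_1$. On $G_1$ everything takes place at a bounded level, although the depth of the representations may tend to infinity, and cuspidality finishes the proof.

It is known that each single multiplicity is finite. This is due to Delorme \cite{De} for symmetric spaces and to Sakellaridis and Venkatesh \cite{SV} for wavefront spherical varieties. Uniform bounds are known over the reals (\cite{Ba}, \cite{KO}), over finite fields (\cite{AA1}, \cite{Sh}) and for the compact groups $G(\Z_p)$ (\cite{AA2}). For $p$-adic groups there are multiplicity one theorems for particular pairs; see \cite{AG} and, among recent works, \cite{LLX}. The complex symmetric pairs are treated in \cite{LXY}. Closest to our subject is the formula of Hakim and Murnaghan \cite{HM} for tame supercuspidal representations. We know of no earlier bound valid for all the representations of an arbitrary $p$-adic symmetric pair, even with $p$ fixed.

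Several ideas used below belong to others. The study of a character through its Fourier coefficients on a small lattice is due to Howe \cite{Ho} and Harish-Chandra \cite{HC}. The choice of a smallest point in the support, and the compact groups of section 6, are coarse versions of the minimal $K$-types of \cite{MP} and of the groups of \cite{Yu}. Section 7 adapts Bernstein's proof of uniform admissibility \cite{Be}. Section 8 adapts an argument of \cite{De}, \cite{KT} and \cite{La}. What is new is to carry all this out uniformly in the depth, with wild ramification allowed.

The constant we obtain is not explicit. We do not treat ramified characters $\chi$, nor spherical varieties which are not symmetric.

Part I deals with a fixed prime and Part II with large primes. Two standard facts are recalled in an Appendix.

\vskip 1cm
\centerline{\Large\bf Part I}
\vskip 0.3cm
\centerline{\Large\bf A fixed prime}

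\section{Introduction}

In section 2 we reduce Theorems 1 and 1$'$ to Theorems 2 and 2$'$. The rest of this Part is the proof of Theorem 2. Section 3 attaches to a representation a subset of the Lie algebra. Sections 4 and 5 find in this subset a point of a simple form. In section 6 we descend to its centralizer, and sections 7 and 8 give the estimates.

For $g\in G$ put $\theta_g=\mathrm{Int}(g)^{-1}\circ\theta\circ\mathrm{Int}(g)$. When $H=G^\theta$, the fixed group of $\theta_g$ is $H_g=g^{-1}Hg$; we call $\h_g$ its Lie algebra. The adjoint action of $G$ on its Lie algebra $\g$ is written $gY$. The symbol $c(N)$ stands for various constants depending only on $N$.

\section{Theorems 2 and 2$'$ imply Theorem 1}

By restriction of scalars we may take $F=\Q_p$ and $\dim G\leq N$.

Let $G'$ be the simply connected cover of the derived group and $Z'$ its center. The center of $G$ and the image of $G'$ generate a normal subgroup of $G$. The quotient embeds in $H^1(F,Z')$, so it has order at most $c(N)$ by Lemma \ref{coh}. By Clifford theory the restriction of $\pi$ to $G'$ is a sum of at most $c(N)$ irreducible representations, which are supercuspidal if $\pi$ is. The involution lifts to $G'$. Its fixed group there is connected (Steinberg), hence maps into $H$. So it is enough to consider the case where $G$ is semi-simple and simply connected and $H=G^\theta$.

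For each $p$ there are only finitely many such pairs $(G,\theta)$ of dimension at most $N$. Indeed this is true over $\overline F$, and each pair has finitely many forms by Lemma \ref{coh}. Theorem 2 therefore takes care of the primes $p\leq p_0(N)$, and Theorem 2$'$ of the others. This proves Theorem 1 for supercuspidal representations of all reductive groups.

An arbitrary $\pi$ is a quotient of a representation induced from a parabolic subgroup $P=MU$ and an irreducible supercuspidal representation $\sigma$ of $M$. We argue as in \cite{Of}. Filtering the induced representation by the orbits of $H$ on $G/P$ gives
\begin{equation}\label{geom}
\dim\Hom_H(\pi,\chi)\leq\sum_{g\in H\backslash G/P}\dim\Hom_{P\cap H_g}(\sigma,\chi_g),
\end{equation}
where $\chi_g$ is the product of a conjugate of $\chi$ by modulus characters, hence is unramified. Over $\overline F\simeq\mathbb C$ there are finitely many triples $(G,\theta,P)$ of dimension at most $N$, each with finitely many orbits. So the number of geometric orbits and the numbers of components of their stabilizers are at most $c(N)$. By Lemma \ref{coh} the sum has at most $c(N)$ terms.

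By \cite[Lemma 2.4]{HW} we may choose each $g$ so that $\theta_g$ preserves a maximal split torus contained in $M$. If $\theta_g(M)=M$, then $P\cap H_g$ contains $M^{\theta_g}$ and the term is at most $c(N)$ by the supercuspidal case. Otherwise $V=M\cap\theta_g(U)$ is the unipotent radical of a proper parabolic subgroup of $M$. For $x$ in the Lie algebra of $V$, the element $\exp(x+\theta_gx)$ is a unipotent element of $P\cap H_g$ whose image in $M$ is $\exp x$. A linear form contributing to (\ref{geom}) is then invariant under $V$, so it is 0. Theorem 1 follows.

The group $G^\theta$ has at most $2^{\dim G}$ components. By Lemma \ref{coh}, $G$ has at most $c(N)$ orbits in $X$. Each orbit is of the form $G/G^{\theta'}$ for some involution $\theta'$, and it contributes the space of $G^{\theta'}$-invariant forms on the contragredient of $\pi$. This gives Theorem 1$'$.

Until the end of Part I we fix $p$, $G$ and $\theta$ as in Theorem 2.

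\section{Linearization and Fourier transform}

Let $\langle\ ,\ \rangle$ be the Killing form and $\psi$ a character of $\Q_p$ with kernel $\Z_p$. For a subgroup $L$ of $\g$ put $L^\perp=\{Y\,|\,\langle Y,L\rangle\subset\Z_p\}$. We define $\exp$ by means of a faithful representation of $G\rtimes\langle\theta\rangle$, so that it commutes with conjugation and with $\theta$.

Let $L_0$ be a sufficiently small multiple of some lattice of $\g$. Then $\exp$ converges on $L_0$ and $[L_0,L_0]\subset p^2L_0$. A sublattice $L$ of $L_0$ is called {\bf small} if $[L,L]\subset p^2L$; in this case $\exp L$ is a group (Lemma \ref{ch}). Put $L_*=pL_0$. We use the following form of Kirillov's formula (\cite{Ho}; for $p=2$ see \cite{Ja} and \cite{BS}).

\medskip
{\sl If $\tau$ is an irreducible character of $\exp L_0$, the restriction of $\tau\circ\exp$ to $L_*$ is a positive multiple of the sum of the characters of $L_*$ in one orbit of $\exp L_0$.}
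\medskip

Let $\pi$ be an irreducible representation of $G$. If $L$ is a lattice contained in a conjugate of $L_0$ and if $Y\in\g$, put
\[ m_\pi(L,Y)=\mathrm{tr}\ \frac1{\mathrm{vol}\,L}\int_L\psi(-\langle Y,x\rangle)\,\pi(\exp x)\,dx .\]
This is a Fourier coefficient of the character of $\pi$. It depends only on $Y$ modulo $L^\perp$. We have $m_\pi(gL,gY)=m_\pi(L,Y)$ and, for $L'\subset L$,
\begin{equation}\label{refine}
m_\pi(L',Y)=\sum_{Y'\in(Y+L'^\perp)/L^\perp}m_\pi(L,Y').
\end{equation}
By Kirillov's formula $m_\pi(L_*,Y)\geq0$. Define
\[\Sigma(\pi)=\{Y\in\g\ |\ m_\pi(L_*,Y)>0\}.\]

\begin{lemma}\label{supp}
The set $\Sigma(\pi)$ is non empty and stable under $\exp L_0$. For $g\in G$ and $Y\in\Sigma(\pi)$, it meets $gY+gL_*^\perp$.
\end{lemma}
For large $k$ the number $m_\pi(p^kL_*,0)$ is the dimension of a non zero space of fixed vectors, so $\Sigma(\pi)\neq\emptyset$ by (\ref{refine}). The stability holds because $\exp L_0$ preserves $L_*$. Put $L'=L_*\cap gL_*$. The function $m_\pi(gL_*,\cdot)$ is non negative and does not vanish at $gY$, so (\ref{refine}) gives $m_\pi(L',gY)>0$. Applying (\ref{refine}) to $L'\subset L_*$ we find a point of $\Sigma(\pi)$ in $gY+L_*^\perp+gL_*^\perp$. Finally $\Sigma(\pi)$ is stable under translation by $L_*^\perp$.\fin

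\section{Harish-Chandra's descent at infinity}

Let $\g_1$ be the centralizer of a semi-simple element of $\g$. Let $G_1$ be the corresponding connected subgroup, $\z$ the center of $\g_1$ and $\q$ the orthogonal complement of $\g_1$. Group the weights $\alpha$ of $\z$ in $\q\otimes\overline F$ into orbits $o$ under the Galois group and $\pm1$. We get an orthogonal decomposition, stable under $G_1$,
\[\g=\g_1\oplus\q=\g_1\oplus\bigoplus_o\q_o .\]
Fix an ultrametric norm on $\g$ which is the maximum of its restrictions to these summands. In this section the constants $C$ depend only on $\g_1$ and on the norm.

For $Z\in\z$ the number $r_o=|\alpha(Z)|$ does not depend on $\alpha\in o$. Put $\mu=\mu(Z)=\min r_o$, and $\mu=\infty$ if $\q=0$. Assume that $\mu\geq1$. Then $G_1$ is the centralizer of $Z$ in $G$. Let $D=D_Z$ be the operator equal to 1 on $\g_1$ and to $p^{k_o}$ on $\q_o$, the integer $k_o$ being defined by
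\[p^{-2}<|p^{2k_o}|\,r_o\leq1 .\]
It is self adjoint and commutes with $G_1$. Let $R$ be the restriction of $D\circ\ad Z\circ D$ to $\q$. Over $\overline F$ it is diagonal in a basis independent of $Z$, and its eigenvalues have absolute values between $p^{-2}$ and 1. Hence $\|R\|\leq C$ and $\|R^{-1}\|\leq C$.

Suppose that $[\q_o,\q_{o'}]$ has a non zero component in $\q_{o''}$. Then three weights taken in $o$, $o'$ and $o''$ have sum 0. So each of $r_o,r_{o'},r_{o''}$ is at most the larger of the two others, hence at most their product divided by $\mu$. Also $[\q_o,\q_{o'}]$ has no component in $\g_1$ unless $o=o'$. It follows that
\begin{equation}\label{br}
\|D^{-1}[Dx,Dy]\|\leq C\mu^{-1/2}\|x\|\,\|y\|,\qquad x,y\in\q .
\end{equation}

\begin{lemma}\label{desc}
There are constants $\eta>0$ and $C_1$, independent of $Z$, with the following property. Let $Y=Z+Y_1+U$ with $Y_1\in\g_1$, $U\in\q$ and
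\[\|Y_1\|\leq\eta\mu,\qquad\|DU\|\leq\eta\mu^{1/2}.\]
Then there exist $x\in\q$ and $Y_1'\in\g_1$ such that
\[\exp(Dx)\,Y=Z+Y_1',\qquad\|x\|\leq C_1\|DU\|,\qquad\|Y_1'-Y_1\|\leq C_1\|DU\|^2 .\]
\end{lemma}
We may assume that $\q\neq0$. Let $D'$ be equal to $D$ on $\q$ and, on $\g_1$, to the largest of the scalars $p^{k_o}$ in absolute value; this scalar is of the order of $\mu^{-1/2}$. For $x\in\q$ put $\rho(x)=D'\circ\ad(Dx)\circ D'^{-1}$. Take $x\in\q_o$. Up to the factor $C\|x\|$, the blocks $\q_{o'}\to\q_{o''}$, $\g_1\to\q_o$ and $\q_o\to\g_1$ of $\rho(x)$ are bounded respectively by
\[(r_{o'}/r_or_{o''})^{1/2},\qquad\mu^{1/2}/r_o,\qquad\mu^{-1/2}.\]
Therefore $\|\rho(x)\|\leq C\mu^{-1/2}\|x\|$ for all $x\in\q$.

Put $y=D'(Y-Z)$. Its component in $\q$ is $DU$, and $\|y\|\leq C\eta\mu^{1/2}$. Since $D'[Dx,Z]=-Rx$, we have
\[D'\bigl(\exp(Dx)Y-Z\bigr)=y-Rx+E(x),\qquad E(x)=\sum_{k\geq1}\Bigl(\frac{\rho(x)^ky}{k!}-\frac{\rho(x)^kRx}{(k+1)!}\Bigr).\]
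Consider the ball $\|x\|\leq\|R^{-1}\|\,\|DU\|$. On it $\|Dx\|$ and $\|\rho(x)\|$ are at most $C\eta$. For $\eta$ small enough the series converge there, and $E$ is Lipschitz with constant $C\eta$. Also $E(0)=0$. So $x\mapsto R^{-1}(DU+E(x)_\q)$ is a contraction of the ball. At its fixed point $\exp(Dx)Y$ belongs to $\g_1$.

It remains to estimate the component of $E(x)$ in $\g_1$. As $\rho(x)$ maps $\g_1$ into $\q$, the term $k=1$ contributes at most $C\mu^{-1/2}\|DU\|^2$. The other terms are at most $C(\mu^{-1/2}\|DU\|)^2\mu^{1/2}$, which is the same bound. Applying $D'^{-1}$ gives the last inequality.\fin

\begin{lemma}\label{sep}
Let $B$ be a bounded subset of $\g_1$. If $\mu(Z)$ is large enough, the following holds for all $Y,Y'\in Z+B$.\\
a) An automorphism of $\g$ which sends $Y$ to $\pm Y'$ preserves $\g_1$, and sends the component of $Y$ in $\z$ to $\pm$ that of $Y'$.\\
b) If $g\in G$ and $gY=Y'$, then $g\in G_1$.
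\end{lemma}
The eigenvalues of $\ad Y$ on $\g_1$ are bounded. On $\q_o$ the operator $\ad(Y-Z)$ is bounded and commutes with $\ad Z$, so the eigenvalues of $\ad Y$ have absolute value $r_o\geq\mu$. Thus $\g_1$ is the sum of the generalized eigenspaces for the eigenvalues of absolute value less than $\mu$. This gives a).

In b) the element $g$ normalizes $\g_1$, so it acts on $\z$ by an element $w$ of a fixed finite group. By a), $wZ-Z$ is bounded. The mean $Z''$ of the $w^iZ$ is therefore at a bounded distance from $Z$, and $\mu(Z'')=\mu(Z)$. So the centralizer of $Z''$ is $G_1$, and it contains $g$.\fin

\section{Reduction to a bounded set}

\begin{proposition}\label{normal}
Let $(\pi_n)$ be a sequence of irreducible representations of $G$. After passing to a subsequence, there exist a centralizer $\g_1$ as in section 4, a bounded subset $B$ of $\g_1$ and elements $Z_n$ of its center, such that $\mu(Z_n)\to\infty$ and $\Sigma(\pi_n)$ meets $Z_n+B$.
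\end{proposition}
Say that $\g_1$ is {\bf attained} if, along a subsequence, $\Sigma(\pi_n)$ contains points $Z_n+Y_n$ such that
\[Z_n\in\z,\qquad Y_n\in[\g_1,\g_1],\qquad(1+\|Y_n\|)/\mu(Z_n)\to0 .\]
The algebra $\g$ is attained, because $\mu=\infty$ for it. Choose $\g_1$ attained and of minimal dimension, and put $\mu_n=\mu(Z_n)$.

Consider the points $Z+Y$ of $\Sigma(\pi_n)$ with $Z\in\z$, $Y\in[\g_1,\g_1]$ and $|\alpha(Z-Z_n)|<\mu_n$ for all weights $\alpha$. They all satisfy $\mu(Z)=\mu_n$, and this set of points does not change if $Z_n$ is replaced by one of these $Z$. So we may assume that $\|Y_n\|$ exceeds by at most 1 the infimum of $\|Y\|$ over this set. We claim that $(Y_n)$ is then bounded, which will prove the Proposition.

If not, after extraction there are scalars $t_n$ such that $|t_n|\to\infty$ and $t_n^{-1}Y_n$ has a limit $Y^0\neq0$. Note that $|t_n|=o(\mu_n)$. Let $S$ be the semi-simple part of $Y^0$. By the Jacobson-Morozov Theorem there are $g_n\in G_1$ with $g_nY^0\to S$. Repeating each term of this sequence often enough, we can arrange that the norm of $\mathrm{Ad}\,g_n$, multiplied by $\|t_n^{-1}Y_n-Y^0\|+|t_n|^{-1}$, tends to 0. Then Lemma \ref{supp} gives points of $\Sigma(\pi_n)$ of the form
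\begin{equation}\label{pt}
Z_n+t_n(S+\varepsilon_n),\qquad\varepsilon_n\in\g,\quad\varepsilon_n\to0 .
\end{equation}

We may take $\varepsilon_n\in\g_1$. Indeed the component $U$ of $t_n\varepsilon_n$ in $\q$ satisfies $\|DU\|=o(|t_n|\mu_n^{-1/2})$, so Lemma \ref{desc} applies. The conjugating element tends to 1, hence preserves $\Sigma(\pi_n)$ for large $n$. The component in $\g_1$ is changed by $o(|t_n|^2/\mu_n)=o(|t_n|)$.

If $S=0$, the point (\ref{pt}) contradicts the choice of $Y_n$. Suppose that $S\neq0$. Since $S\in[\g_1,\g_1]$, its centralizer $\g_2$ in $\g_1$ is a proper subalgebra. It is the centralizer in $\g$ of $Z_n+t_nS$ for large $n$. The map $G_1\times\g_2\to\g_1$ is submersive at $(1,S)$. Conjugating by elements of $G_1$ which tend to 1, we may therefore take $\varepsilon_n\in\g_2$.

Now the component of (\ref{pt}) in $[\g_2,\g_2]$ is $o(|t_n|)$. Its component in the center of $\g_2$ is $Z_n+t_nS+o(|t_n|)$. The eigenvalues of this central component are of the order of $|t_n|$ on $\g_1/\g_2$, and at least $\mu_n$ in absolute value on $\g/\g_1$. So $\g_2$ is attained, a contradiction.\fin

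Assume that Theorem 2 is false. Choose supercuspidal representations $\pi_n$ and unramified characters $\chi_n$ such that $\dim\Hom_H(\pi_n,\chi_n)$ tends to infinity or is infinite. We apply the Proposition and fix $\g_1$, $B$ and $(Z_n)$.

\section{Descent to the centralizer}

We first choose the norm with more care. Let $A_1$ be a maximal split torus of $G_1$ and $M_1$ its centralizer in $G_1$. Let $\nu:M_1\to X_*(A_1)\otimes\mathbb R$ be the homomorphism such that $|\lambda(a)|=p^{\langle\lambda,\nu(a)\rangle}$ for $a\in A_1$ and $\lambda\in X^*(A_1)$. There exist a compact open subgroup $K_1$ of $G_1$, containing the kernel of $\nu$, and a norm on $\g$ such that:

\medskip
\noindent(i) $G_1=K_1M_1K_1$, and the norm is invariant under $K_1$;\\
(ii) the norm is the maximum of its restrictions to the weight spaces of $A_1$ in $\g_1$ and in the $\q_o$;\\
(iii) $\|mx\|=p^{\langle\lambda,\nu(m)\rangle}\|x\|$ if $m\in M_1$ and $x$ has weight $\lambda$.
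\medskip

To see this, take a special point $y$ of the apartment of $A_1$ in the extended building of $G_1$, and let $K_1$ be its stabilizer \cite[3.3.3]{Ti}. Over a suitable finite Galois extension $E$, this apartment lies in the apartment of a split maximal torus containing $A_1$ \cite[2.6]{Ti}, and $G_1$ is a Levi subgroup of $G$. So $y$ defines a point of the building of $G(E)$. We restrict to $\g$ the Moy-Prasad norm of $\g\otimes E$ at this point \cite{MP}. It is split by the root decomposition, which gives (ii). The group $M_1$ acts on the apartment of $A_1$ by translations, which gives (iii).

Let $\Lambda=\Lambda_1\oplus\Lambda_\q$, where $\Lambda_1$ is the ball of radius $\varepsilon$ in $\g_1$ and $\Lambda_\q$ is the ball of radius $\delta$ in $\q$. The dual lattices $\Lambda_1^\perp$ and $\Lambda_\q^\perp$ are taken in $\g_1$ and in $\q$. Let $\delta^*$ be the maximum of the norm on $\Lambda_\q^\perp$. Let $\Lambda^\sharp$ be the sum of $\Lambda_1$ and of the ball of radius $\max(\delta,C_1\delta^*)$ in $\q$. We call $\Lambda$ {\bf admissible} if:

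\medskip
\noindent(A1) $\langle R\Lambda_\q,\Lambda_\q\rangle\subset p\Z_p$ for the operators $R$ attached to all the $Z_n$;\\
(A2) $\Lambda_1\subset L_*$, $\ \exp\Lambda_1\subset K_1$ and $[\Lambda_1,\Lambda^\sharp]\subset p^2\Lambda$;\\
(A3) $\Lambda_1^\perp$ contains $B$ and the ball of radius $C_1\delta^{*2}$ in $\g_1$.
\medskip

\noindent These conditions hold if we take first $\delta$ and then $\varepsilon$ small enough. So every lattice contains an admissible one. The lattices called $\Lambda$ will never depend on $n$. All the assertions below are meant for $n$ large enough, depending on these lattices, and we drop the index $n$.

Let $\Lambda$ be admissible. Put $L=D\Lambda$ and $L^\sharp=D\Lambda^\sharp$, so that $L^\perp=\Lambda_1^\perp\oplus D^{-1}\Lambda_\q^\perp$. By (A2) and (\ref{br}) we have $L^\sharp\subset L_*$ and $[L^\sharp,L^\sharp]\subset p^2L$. By Lemma \ref{ch}, $J=\exp L$ is a normal subgroup of $\exp L^\sharp$, and its index $[\Lambda^\sharp:\Lambda]$ does not depend on $n$. For $x,y\in\Lambda$ we have $\langle Z,[Dx,Dy]\rangle=\langle Rx_\q,y_\q\rangle$. By (A1) and Lemma \ref{ch} the formula
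\[\vartheta(\exp x)=\psi(\langle Z,x\rangle)\]
defines a character of $J$. Let $I$ be its stabilizer in $\exp L^\sharp$. Let $W=W(\Lambda)$ be the $\vartheta$-eigenspace of $J$ in $\pi$, and $e=e(\Lambda)$ the projector onto it. The groups $I$ and $K_1$ normalize $(J,\vartheta)$, so they commute with $e$.

\begin{lemma}\label{frob}
The space $W$ is not 0. Every element of $Z+L^\perp$ is conjugate under $I$ to an element of $Z+\Lambda_1^\perp$.
\end{lemma}
We have $\dim W=m_\pi(L,Z)$. By (A3) the coset $Z+L^\perp$ meets $\Sigma(\pi)$, so this number is positive by (\ref{refine}).

Let $Y=Z+Y_1+U$ be in $Z+L^\perp$. Then $Y_1$ is bounded and $\|DU\|\leq\delta^*$. Lemma \ref{desc} gives $\xi\in\exp L^\sharp$ such that $\xi Y=Z+Y_1'$, and $Y_1'\in\Lambda_1^\perp$ by (A3). The element $\xi$ preserves $L^\perp$ and sends one point of $Z+L^\perp$ into this coset. So it preserves the coset, which means that $\xi\in I$.\fin

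Consider the set of $g\in G$ such that $\theta_g(G_1)=G_1$. It is a finite union of double cosets $H\gamma_jG_1$. Indeed, in the variety of conjugates of $G_1$, the orbits of $G^\theta$ on the set of $\theta$-stable points are open, as one sees on the tangent spaces. Hence there are finitely many geometric orbits, and finitely many rational ones by Lemma \ref{coh}. Moreover $G_1$ has finite index in its normalizer. Put $\theta_j=\theta_{\gamma_j}$.

\begin{proposition}\label{conf}
a) If $g\in G$ and $e\pi(g)e\neq0$, then $g\in IG_1I$.\\
b) There is a bounded subset $B'$ of $\z$, independent of $n$, with the following property. Let $\ell\in\Hom_H(\pi,\chi)$ and $g\in G$. If $\ell\circ\pi(g)$ is not 0 on $W$, then $g\in H\gamma_jG_1I$ for some $j$ such that $Z+\theta_jZ\in B'$.
\end{proposition}
In a) the character $\vartheta$ and its conjugate by $g$ agree on $\exp(L\cap gL)$. So $Z-gZ$ belongs to $(L\cap gL)^\perp=L^\perp+gL^\perp$, and $g$ sends some point of $Z+L^\perp$ to another one. By Lemma \ref{frob} some element of $IgI$ sends a point of $Z+\Lambda_1^\perp$ to another one. It belongs to $G_1$ by Lemma \ref{sep}.

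In b), since $\chi$ is unramified, $\vartheta$ is trivial on $\exp(L\cap\h_g)$. So $Z\in L^\perp+\h_g^\perp$, and there is $Y\in Z+L^\perp$ with $\theta_gY=-Y$. Replacing $g$ by an element of $gI$ we may assume that $Y\in Z+\Lambda_1^\perp$. By Lemma \ref{sep}, $\theta_g$ preserves $G_1$ and changes the sign of the component of $Y$ in $\z$. Thus $g\in H\gamma_jG_1$ for some $j$, and $\theta_g=\theta_j$ on $\z$. The component of $Y$ in $\z$ differs from $Z$ by a bounded element, so $Z+\theta_jZ$ is bounded.\fin

\section{The support of the coefficients}

\begin{proposition}\label{unif}
Let $\Lambda$ be admissible. There are an integer $d$ and a compact subset $\Omega$ of $G_1$, both independent of $n$, such that $\dim W\leq d$ and $e\pi(g)e=0$ for $g\in G_1\setminus\Omega$.
\end{proposition}
For $m\in M_1$ let $T_m$ be the operator $e\pi(m)e$ on $W$. The non zero weights of $A_1$ in $\g$ cut $X_*(A_1)\otimes\mathbb R$ into finitely many closed chambers. We claim that
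\begin{equation}\label{mult}
T_mT_{m'}=T_{mm'}\qquad\hbox{if $\nu(m)$ and $\nu(m')$ lie in the same chamber.}
\end{equation}
By (ii) we have $L=L_-\oplus L_{\mathrm c}\oplus L_+$, according as the weight is negative, zero or positive inside the chamber. By (iii), $m(L_-\oplus L_{\mathrm c})\subset L$ and $m'^{-1}L_+\subset L$. By Lemma \ref{ch} each $u\in J$ is a product $u'u''$ with $u'\in\exp(L_-\oplus L_{\mathrm c})$ and $u''\in\exp L_+$. As $M_1$ fixes $Z$, we get
\[e\pi(m)\pi(u)\pi(m')e=\vartheta(u)\,e\pi(mm')e .\]
Integrating against $\vartheta^{-1}$ over $J$ proves (\ref{mult}).

Fix a chamber. By Gordan's Lemma there are elements $a_1,\dots,a_l$ of $A_1$ with $\nu(a_i)\neq0$, and a finite subset $\Phi$ of $M_1$, all mapped by $\nu$ into the chamber, with the following property. Every $m\in M_1$ which is mapped into the chamber can be written
\[m=k\,m_0\,a_1^{s_1}\cdots a_l^{s_l},\qquad k\in\ker\nu,\quad m_0\in\Phi,\quad s_i\geq0 .\]
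By (\ref{mult}), $T_m=\pi(k)T_{m_0}T_{a_1}^{s_1}\cdots T_{a_l}^{s_l}$, and the $T_{a_i}$ commute.

Since $\pi$ is irreducible, the operators $e\pi(g)e$ span $\mathrm{End}(W)$. By Proposition \ref{conf} and (i) it is enough to take $g\in IK_1M_1K_1I$. Up to scalars, the group $I$ induces at most $[\Lambda^\sharp:\Lambda]$ operators on $W$, and $K_1$ induces at most $[K_1:\exp\Lambda_1]$. Therefore $\mathrm{End}(W)$ is the sum of a bounded number of subspaces $u\,{\mathcal A}\,u'$. Here $u$ and $u'$ are operators, and $\mathcal A$ is the commutative algebra generated by the $T_{a_i}$ for one of the chambers.

A commutative algebra of endomorphisms of $W$ with $l\geq1$ generators has dimension at most $(\dim W)^{2-2^{1-l}}$ (\cite{Be}, \cite[4.10]{BZ}). Hence
\[(\dim W)^2\leq c\,(\dim W)^{2-2^{1-l}}\]
with $c$ and $l$ independent of $n$. This bounds $\dim W$ by some integer $d$.

The coefficients of $\pi$ have compact support, and the powers of $a_i$ leave every compact set. By (\ref{mult}) the operator $T_{a_i}$ is nilpotent, so $T_{a_i}^d=0$. Thus $T_m=0$ as soon as one exponent $s_i$ is at least $d$. The remaining elements $m$ form a compact set independent of $n$, and we conclude by (i).\fin

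\section{The invariant linear forms}

Fix an admissible lattice $\Lambda$, with the corresponding $W$ and $B'$. For $\ell\in\Hom_H(\pi,\chi)$ put $\ell_j=\ell\circ\pi(\gamma_j)$. This form transforms under $H_{\gamma_j}$ by an unramified character. Call $j$ {\bf relevant} if $Z+\theta_jZ\in B'$. The translates of $W$ span $\pi$, and $W$ is stable under $I$. So Proposition \ref{conf} shows that $\ell=0$ as soon as $\ell_j$ vanishes on $\pi(G_1)W$ for all relevant $j$.

We use the polar decomposition of Benoist and Oh \cite{BO}, which holds for every $p$. For each $j$ it provides a compact subset $\Omega_j$ of $G_1$ and finitely many split tori $A\subset G_1$, on which $\theta_j$ acts by inversion, such that $G_1$ is the union of the sets $G_1^{\theta_j}A\,\Omega_j$.

\begin{lemma}\label{wave}
Let $A$ be one of these tori. There is a compact subset $\Omega'$ of $G_1$, independent of $n$, such that, if $j$ is relevant, $\ell_j$ vanishes on $\pi(a\,\omega)W$ for all $a\in A\setminus\Omega'$ and $\omega\in\Omega_j$.
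\end{lemma}
The involution $\theta_j$ permutes the weight spaces of $A$ in $\g_1$ and in the $\q_o$. Choose a lattice $\Lambda'$, stable under $\theta_j$, which is the direct sum of its intersections with these spaces. After multiplying it by a power of $p$ we may assume that
\[\Lambda'\subset\Lambda\cap\omega\Lambda\quad(\omega\in\Omega_j),\qquad[\Lambda'\cap\g_1,\Lambda']\subset p^2\Lambda',\qquad\langle B',\Lambda'\rangle\subset2\Z_p .\]
By (\ref{br}) the lattice $L'=D\Lambda'$ is small. Let $e'$ be the projector onto the $\vartheta$-eigenspace $W'$ of $\exp L'$. Since $\omega$ fixes $Z$ and commutes with $D$, we have $\pi(\omega)W\subset W'$.

Suppose that $j$ is relevant, and write $\h_j$ for $\h_{\gamma_j}$. Since $Z+\theta_jZ$ is bounded, $|\alpha(\theta_jZ)|=|\alpha(Z)|$ for every weight $\alpha$. So $D$ commutes with $\theta_j$, and $L'$ is stable under $\theta_j$. For $x\in L'\cap\h_j$ we have
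\[\langle Z,x\rangle=\tfrac12\langle Z+\theta_jZ,x\rangle\in\Z_p ,\]
because only the component of $x$ in $\g_1$ matters and this component is in $\Lambda'$. Thus $\vartheta$ is trivial on $\exp(L'\cap\h_j)$.

Let $a\in A$. Let $L'_+$ be the sum of the components of $L'$ whose weight $\lambda$ satisfies $|\lambda(a)|\geq1$. It is a Lie subring contained in $aL'$. If $x$ lies in one of the other components, then $\theta_jx\in L'_+$ and $x=(x+\theta_jx)-\theta_jx$. Hence $L'=(L'\cap\h_j)+L'_+$ and, by Lemma \ref{ch},
\[\exp L'=\exp(L'\cap\h_j)\,\exp L'_+ .\]
Take $w'\in W'$. The vector $\pi(a)w'$ transforms by $\vartheta$ under $\exp L'_+$, and $\ell_j$ is invariant under $\exp(L'\cap\h_j)$. So $\ell_j(\pi(u)\pi(a)w')=\vartheta(u)\,\ell_j(\pi(a)w')$ for all $u\in\exp L'$. Integrating over $u$ we obtain
\[\ell_j(\pi(a)w')=\ell_j\bigl(e'\pi(a)e'w'\bigr).\]
Choose an admissible lattice $\Lambda''\subset\Lambda'$. Then $e'=e'e(\Lambda'')=e(\Lambda'')e'$. By Proposition \ref{unif}, applied to $\Lambda''$, the right hand side vanishes for $a$ outside a compact set independent of $n$.\fin

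There are finitely many pairs $(j,A)$. So there is a compact subset $\Omega''$ of $G_1$, independent of $n$, such that $\ell$ is determined by the restrictions of the $\ell_j$ to $\pi(\Omega'')W$. Choose an admissible lattice $\Lambda_0$ contained in $\omega\Lambda$ for all $\omega\in\Omega''$. Then $\pi(\Omega'')W\subset W(\Lambda_0)$. If $s$ is the number of the $\gamma_j$, we get
\[\dim\Hom_H(\pi_n,\chi_n)\leq s\,\dim W(\Lambda_0)\]
for all large $n$. By Proposition \ref{unif} the right hand side is bounded. This contradicts the choice of the sequence.

\medskip
\noindent{\bf Conclusion\pointir Theorem 2 is true for every prime $p$.}

\vskip 1cm
\centerline{\Large\bf Part II}
\vskip 0.3cm
\centerline{\Large\bf Large primes}

\section{Introduction}

We now prove Theorem 2$'$. For large $p$ the supercuspidal representations are known explicitly, and the descent of section 6 has an exact counterpart in the work of Yu and of Hakim and Murnaghan. The proof is a short deduction from published results, which we first state.

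Let $G$ be semi-simple and simply connected over $\Q_p$, of dimension at most $N$, and let $H=G^\theta$. The case $\theta=1$ is trivial and we exclude it. The group $G$ splits over an extension of degree at most $c(N)$, so it has a faithful rational representation of dimension at most $c(N)$. We choose $p_0(N)\geq2$ so large that, for $p>p_0(N)$, this extension is tame and $p$ does not divide the order of the Weyl group.

By \cite[Theorem 8.1]{F1} every irreducible supercuspidal representation $\pi$ then comes from Yu's construction (\cite{Yu}, \cite{F2}). Thus $\pi$ is compactly induced from an irreducible representation $\kappa$ of a compact open subgroup $K$. The construction also gives a normal pro-$p$ subgroup $K_+$ of $K$, on which $\kappa$ is a multiple of a character $\vartheta$, and a twisted Levi subgroup $G^0$ such that $K\cap G^0$ is the stabilizer of a vertex of the building of $G^0$. We need three facts.

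\medskip
\noindent(Y) {\sl An element of $G$ which intertwines $(K_+,\vartheta)$ belongs to $KG^0K$} \cite[Proposition 4.1]{Yu}.

\medskip
\noindent(HM) {\sl If $\theta'$ is an involution of $G$ and $\Hom_{K\cap G^{\theta'}}(\kappa,1)\neq0$, then $\theta'$ preserves $K$ and $K_+$} \cite[Propositions 3.14, 5.7 and 5.20]{HM}. Hypothesis C of that paper is satisfied here, since twisted Levi subgroups of $G$ have simply connected derived groups \cite[\S3.5]{Ka}.

\medskip
\noindent(AA) {\sl Let $p$ be odd. Let $\Gamma$ be a finite group whose quotient by its largest normal $p$-subgroup embeds in $GL(m,\mathbb F_p)$, and let $\theta'$ be an involution of $\Gamma$. In any irreducible representation of $\Gamma$, the dimension of the space of vectors fixed by $\Gamma^{\theta'}$ is bounded in terms of $m$ alone} \cite{AA2}.
\medskip

Since $\chi$ is unramified, Mackey's formula reads
\begin{equation}\label{mackey}
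\Hom_H(\pi,\chi)=\prod_{g\in H\backslash G/K}\Hom_{K\cap H_g}(\kappa,1).
\end{equation}
We bound the number of non zero factors and then the dimension of each one.

\section{The double cosets which contribute}

\begin{proposition}
At most $c(N)$ factors of {\rm(\ref{mackey})} are not 0.
\end{proposition}
Replacing $\theta$ by some $\theta_g$, we may assume that the factor for $g=1$ is not 0. Suppose that the factor for $g$ is not 0. By (HM), $\theta_g$ preserves $K$ and $K_+$, and $\vartheta$ is trivial on the fixed points of $\theta_g$ in $K_+$. As $p$ is odd, an element of $K_+$ is the product of an element fixed by $\theta_g$ and of an element inverted by $\theta_g$. Hence $\vartheta\circ\theta_g=\vartheta^{-1}$. The same is true for $\theta$.

Put $s=g^{-1}\theta(g)$, so that $\theta_g=\mathrm{Int}(s)\circ\theta$. Then $s$ normalizes $K$ and $(K_+,\vartheta)$. By (Y) we have $s\in Kg_0K$ with $g_0\in G^0$. The element $g_0$ normalizes $K\cap G^0$, so it fixes the corresponding vertex and belongs to $K$. Thus $s\in K$, and $s\theta$ is an element of order 2 of $\widetilde K=K\rtimes\langle\theta\rangle$.

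The $K$-conjugacy class of $s\theta$ determines $HgK$. Indeed, if $g'^{-1}\theta(g')=k^{-1}s\,\theta(k)$ with $k\in K$, then $g'(gk)^{-1}$ is fixed by $\theta$. This class is also the $\widetilde K$-conjugacy class of $s\theta$, because $s\theta$ commutes with itself and is not in $K$. So it is enough to bound the number of classes of elements of order 2 in $\widetilde K$.

This group is a compact subgroup of $GL(m,\Q_p)$ with $m\leq c(N)$. Its Sylow 2-subgroups are finite, since $p$ is odd, and any one of them meets every class of elements of order 2. By Jordan's Theorem such a subgroup has a normal abelian subgroup $A$ of index at most $c(N)$, and $A$ is generated by $m$ elements. If $x$ has order 2, the elements of $Ax$ with square 1, taken up to conjugation by $A$, correspond to $H^1(\langle x\rangle,A)$. This group is a subquotient of $A$ killed by 2, so it has at most $2^m$ elements.\fin

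\section{The contribution of one double coset}

Take a non zero factor of (\ref{mackey}); by (HM) the involution $\theta_g$ preserves $K$. The group $K$ preserves a lattice in a faithful representation of $G$ of dimension $m\leq c(N)$. Reducing modulo $p$ and taking the semi-simplification, we get a homomorphism $K\to GL(m,\mathbb F_p)$. Its kernel $K_p$ is a pro-$p$ group. It is the largest normal pro-$p$ subgroup of $K$, because a normal $p$-subgroup acts trivially on a semi-simple module in characteristic $p$.

Let $K'\subset K_p$ be an open normal subgroup of $K$, stable under $\theta_g$, on which $\kappa$ is trivial. Since $p$ is odd, $K\cap H_g$ maps onto the fixed group of $\theta_g$ in $\Gamma=K/K'$. By (AA), applied to the dual of $\kappa$, the factor has dimension at most $c(N)$.

\medskip
\noindent{\bf Conclusion\pointir Theorem 2$'$ is true, and so are Theorems 1 and 1$'$.}

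\vskip 1cm
\centerline{\Large\bf Appendix: Galois cohomology and small lattices}
\vskip 0.5cm

\begin{alemma}\label{coh}
Let $S$ be a linear algebraic group over $\Q_p$. The cardinality of $H^1(\Q_p,S)$ is bounded in terms of $\dim S$ and of the number of components of $S$, independently of $p$.
\end{alemma}
The number of extensions of $\Q_p$ of a given degree is finite, and it is bounded independently of $p$ because these extensions are tame for large $p$. This settles the case where $S$ is finite. By twisting we are reduced to a connected group, and we may divide by the unipotent radical. Then $H^1(\Q_p,S)$ is in bijection with the torsion subgroup of the coinvariants of the algebraic fundamental group $\pi_1(S)$ \cite{Ko}. The torsion of $\pi_1(S)$ is bounded in terms of $\dim S$. On the quotient lattice, of rank at most $\dim S$, the Galois group acts through a finite group of bounded order, and this order kills the torsion of the coinvariants.\fin

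\begin{alemma}\label{ch}
Let $L$ be a small lattice, in the sense of section 3.\\
a) The set $\exp L$ is a compact open subgroup, and $\exp$ carries Haar measure to Haar measure. For $x,y\in L$, the element $\log(\exp x\exp y)-x-y$ belongs to $p^{-1}[L,L]$.\\
b) If $L'$ is a sublattice of $L$ and $[L,L]\subset p^2L'$, then $\exp L'$ is normal in $\exp L$, of index $[L:L']$.\\
c) If $L=L_1+L_2$, where $L_1$ and $L_2$ are closed Lie subrings, then $\exp L=\exp L_1\exp L_2$.
\end{alemma}
Assertion a) follows from the usual estimates for the coefficients of the Campbell-Hausdorff series \cite[Chapters 6 and 9]{DDMS}. For b), the operators $e^{\ad x}$, $x\in L$, preserve $L'$, and the index is a quotient of volumes. For c), the same estimates show that
\[(x_1,x_2)\mapsto\log(\exp x_1\exp x_2)-x_1-x_2\]
sends pairs which are congruent modulo $p^kL$ to elements which are congruent modulo $p^{k+1}L$. Given $x\in L$, one then solves $\exp x=\exp x_1\exp x_2$ by successive approximations.\fin

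\end{document}
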